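\documentclass{llncs}
\usepackage{times}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\err}{\mathrm{err}}

\title{Optimal Path-Reporting Approximate Distance Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
We show that for every integer $k\ge1$, every weighted undirected graph on $n$ vertices has a {\em path-reporting} distance oracle with stretch $2k-1$, size $O(n^{1+1/k})$ and constant query time, in addition to the time needed to write down the path. The tradeoff is optimal under the girth conjecture of Erd\H{o}s. It was previously known only for oracles that report a distance estimate and no path.
\end{abstract}

\section{Introduction}

\subsection{Distance Oracles}
An {\em approximate distance oracle} for a weighted undirected graph $G=(V,E)$ answers a query $u,v\in V$ with a number between $d_G(u,v)$ and $\alpha\cdot d_G(u,v)$, where $\alpha$ is the {\em stretch}. The oracle is {\em path-reporting} if it can also list a $u$-$v$ path of that length. The time spent on listing must be linear in the number of edges of the path, and is not counted in the {\em query time}. Size is measured in words.

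Thorup and Zwick \cite{TZ05} constructed a path-reporting oracle with stretch $2k-1$, size $O(kn^{1+1/k})$ and query time $O(k)$. Wulff-Nilsen \cite{W13} lowered its query time to $O(\log k)$, and very recently Chechik and Lifshitz \cite{CL26} lowered it to $O(\log\log k)$. If only an estimate is required, more is known. Mendel and Naor \cite{MN07} obtained stretch $O(k)$ with size $O(n^{1+1/k})$ and constant query time, and Chechik \cite{C14,C15} brought the stretch down to $2k-1$. Under the girth conjecture of Erd\H{o}s, stretch below $2k+1$ requires $\Omega(n^{1+1/k})$ bits \cite{TZ05}, and $\Omega(n^{1+1/k})$ words if paths are to be reported \cite{C15}.

\subsection{Reporting Paths in Small Space}
The size bound of Thorup and Zwick never drops below $n\log n$. The first path-reporting oracles of smaller size are due to Elkin, Neiman and Wulff-Nilsen \cite{ENW16}. For graphs of polynomial diameter they achieved size $O(sn)$ with stretch $O(\sqrt{s}\cdot n^{2/\sqrt{s}})$, and they gave a better tradeoff for unweighted graphs. They asked whether linear size is compatible with polylogarithmic stretch.

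A sequence of papers \cite{EP16,NS24,ES23,CZ24} answered this question and went on to reduce the stretch. Elkin and Shabat \cite{ES23} obtained stretch $(4+\epsilon)k$ and query time $O(\log k)$, with size $O(n^{1+1/k})$ as long as $k\le\log n/(\log\log n\cdot\log\log\log n)$. The best known oracle of size $O(n^{1+1/k})$ for all $k$ is that of Chechik and Zhang \cite{CZ24}, with stretch $12k$ and query time $O(\log\log k)$. The existence of a path-reporting oracle with stretch $2k-1$, size $O(n^{1+1/k})$ and small query time is posed as an open problem in the full version of \cite{ES23}.

\subsection{Our Results}
We solve this problem. For every $k\ge1$ we give a path-reporting oracle with
\[
\text{stretch } 2k-1,\qquad \text{size } O(n^{1+1/k}),\qquad \text{query time } O(1).
\]
The weights are arbitrary, and all three bounds hold in the worst case. The formal statement is Theorem~\ref{thm:main}. Compared with \cite{CZ24}, the stretch drops from $12k$ to $2k-1$. Compared with \cite{CL26}, the size drops by a factor of $k$. In both comparisons the query time becomes constant. In the terms of \cite{ENW16}, size $O(sn)$ suffices for stretch $2\lceil\log_s n\rceil-1$ for every $s\ge2$, whatever the diameter.

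We make no claim about preprocessing time. Our oracle is centralized, so it does not improve the labeling and routing schemes of \cite{ENW16}.

\subsection{Overview of Techniques}
We first build a coarse oracle. Around every vertex we look at the radii of the balls with $n^{5/6},n^{(5/6)^2},\dots$ vertices. When two successive radii are far apart, the scales between them are served by a table of exact paths between a few landmarks. When they are close, a single sparse cover suffices. Deep levels have stretch to spare, and we spend it on contracting the graph, so that their sizes sum geometrically. The level of a query is found with $O(1)$ word operations. This oracle already has stretch $2k-1$, except at $O(1)$ {\em critical} distance scales per vertex.

For the critical scales we take a Thorup--Zwick hierarchy that has slightly more than $k$ levels and is therefore cheaper per level. We use its levels as random shifts, at all scales simultaneously. A convexity argument shows that a query has to try only $O(1)$ scales. This can fail only if the balls around an endpoint grow at almost exactly the extremal rate. Such pairs are served by a second clustering, in which each center uses its own scale and larger scales have priority. We cannot afford to store the paths of this clustering edge by edge. However, near-extremal growth makes the first hierarchy very accurate at {\em half} the scale, and this lets us assemble each path from $O(1)$ pieces that are already stored.

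\subsection{Related Work}
Several of our tools are adapted from earlier work. Clustering by random shifts goes back to \cite{LS93,MPX13}, and was applied to spanners in \cite{MPVX15,EN19,FGV21}. Storing exact paths between landmarks by counting their intersections is an idea of Coppersmith and Elkin \cite{CE06}, brought to oracles by Elkin and Pettie \cite{EP16}. Neiman and Shabat \cite{NS24} used Bor\r{u}vka-type star contractions to shrink a path-reporting oracle. Wulff-Nilsen \cite{W13} and Chechik \cite{C14} refine a coarse distance estimate by probing a few preselected levels. Appendix~\ref{sec:prefix} uses a technique from deterministic hashing \cite{HMP01}, and Appendix~\ref{sec:lists} follows the analysis of near-additive spanners and preservers \cite{EP04,ES23}. We prove the versions that we need. Path-reporting oracles can also be derived from spanning tree covers \cite{ACEFN20,ES26}, with size $\Omega(n\log n)$.

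\subsection{Organization of the Paper}
Section~\ref{sec:pre} fixes notation, and Section~\ref{sec:tools} develops three building blocks. The coarse oracle is in Section~\ref{sec:coarse}, and the optimal oracle is in Section~\ref{sec:main}. Two auxiliary lemmas are proved in the appendices.

\section{Preliminaries}\label{sec:pre}
Let $G=(V,E)$ be a connected graph on $n$ vertices with positive edge weights, and write $d(\cdot,\cdot)$ for $d_G$. The {\em length} of a path is its total weight. As in \cite{ENW16}, a reported path may repeat vertices. In every graph we fix shortest paths $\pi(x,y)$ consistently, so that reversals and subpaths of fixed paths are fixed paths. Two fixed paths that meet therefore intersect in a subpath. Other ties are broken by a fixed order on the vertices or edges.

We work on a word RAM. A word holds $O(\log n)$ bits or one length, and lengths are only added, subtracted and compared. We use the following static structures, all of linear size and constant worst-case query time: dictionaries \cite{FKS84}, predecessor search among $\log^{O(1)}n$ integers of $O(\log n)$ bits \cite{FW93}, and lowest common ancestors and level ancestors in trees \cite{HT84,BF04}. The most significant bit of a word can also be found in constant time \cite{FW93}. We say that a structure {\em finds} a path if, in $O(1)$ time, it computes the length of the path and a description from which the path can be listed in linear time.

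Put $t=n^{1/k}$. We assume throughout that $k\ge k_0$ and $t\ge t_0$, for sufficiently large absolute constants $k_0,t_0$. This loses nothing. If $t<t_0\le n$, we lower $k$ to $\lfloor\ln n/\ln t_0\rfloor$, and then $t_0\le t\le t_0^2$. If $k<k_0$ or $n<t_0$, the oracle of \cite{TZ05} already has the required parameters.

\begin{definition}
For a graph $H$ with $|H|$ nodes, a node $x$ and a real $S>0$, let $R_H(x,S)$ be the least $r$ such that more than $S$ nodes lie within distance $r$ of $x$. If $|H|\le S$, let $R_H(x,S)=\infty$.
\end{definition}
At most $S$ nodes are at distance less than $R_H(x,S)$ from $x$. The function $R_H(x,S)$ is $1$-Lipschitz in $x$ and nondecreasing in $S$.

Let $\theta=(5/6)^{1/4}$, and let $L$ be the least integer with $\theta^{4L}\le1/(5k)$. Put $S_\ell=n^{\theta^{4\ell}}$ for $0\le\ell\le L$, and $S_{L+1}=1/2$. Then $L=\Theta(\log k)$ and
\[
S_{\ell+1}=S_\ell^{5/6}\quad(\ell<L),\qquad 2\le S_L\le t^{1/5},\qquad k\theta^{2L}\ge1 .
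\]
We write $R_\ell(x)=R_G(x,S_\ell)$. Note that $R_0(x)=\infty$ and $R_{L+1}(x)=0$.

\section{Tables, Local Covers and Contractions}\label{sec:tools}
In this section $H$ is a connected weighted graph, and we drop the subscript from $R_H$.

\begin{lemma}[Tables]\label{lem:table}
Let $0<s\le S$ and $s<|H|$. There is a structure of size $O(|H|\cdot(1+S^5/s^6))$ that, given nodes $x,y$, either fails or finds an $x$-$y$ path. If $R(x,S)\ge100\,(R(x,s)+d_H(x,y))$, it finds a path of length at most $d_H(x,y)+4R(x,s)+4R(y,s)$.
\end{lemma}
\begin{proof}
Call the closed ball of radius $R(x,s)$ around $x$ its {\em small ball}. Scan the nodes by nondecreasing $R(x,s)$, and make $x$ a {\em landmark} if its small ball is disjoint from those of the earlier landmarks. There are at most $|H|/s$ landmarks, and the nearest landmark $p(x)$ is within $2R(x,s)$ of $x$. We store a shortest path forest rooted at the landmarks. We also store $\pi(p,q)$ for every ordered pair of landmarks with $\max\{d_H(p,q),R(p,s)\}\le R(p,S)/20$.

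Suppose that the stored path $\pi(p',q')$ meets the stored path $\pi(p,q)$, and let $R=R(p,S)$ be finite. From $R(p',S)\le R+(R+R(p',S))/20$ we get $R(p',S)\le21R/19$, so $p'$ and $q'$ are within $R/9$ of $p$. Their small balls lie within $R/9+(R/20+R/9)<R$ of $p$. Small balls of landmarks are disjoint, so there are at most $S/s$ candidates for each of $p',q'$. This bound is trivial if $R=\infty$. Hence there are at most $|H|S/s^2$ stored paths, and each meets at most $(S/s)^2$ stored paths, itself included.

Mark the endpoints of the intersection of every two stored paths, equal or not, and cut all stored paths at the marks. A mark on a path is caused by two paths that meet it, so each path is cut into $O((S/s)^4)$ segments. Any two segments coincide or have disjoint interiors. We keep each segment once, and each path as a list of segments. This gives the size bound.

A query goes from $x$ to $p(x)$, then to $p(y)$ if this pair is stored, and then to $y$. The length is at most $d_H(x,y)+4R(x,s)+4R(y,s)$. With $r=R(x,s)$ we have $d_H(p(x),p(y))\le4r+3d_H(x,y)$, $R(p(x),s)\le3r$ and $R(p(x),S)\ge R(x,S)-2r$. So the pair is stored under the stated condition.\qed
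\end{proof}
The {\em $\ell$-table} of $H$ is this structure for $(S,s)=(S_\ell,S_{\ell+1})$. Its size is $O(|H|)$ for $\ell<L$, and $O(t|H|)$ for $\ell=L$.

\begin{lemma}[Local covers]\label{lem:cover}
Let $S\ge2$ and $0<\sigma\le1/16$. One can randomly assign to every node $x$ a set of nodes $N(x)$ and a node $c(x)\in N(x)$, and store a path from $x$ to each $w\in N(x)$ in total space $O(\sum_x|N(x)|)$, such that:
\begin{enumerate}
\item[(a)] If $d_H(x,y)\le\sigma R(x,S)/4$, then $c(y)\in N(x)$.
\item[(b)] If $c(y)\in N(x)$, the stored paths from $x$ and $y$ to $c(y)$ have total length less than $R(x,S)$.
\item[(c)] For every $w$, at most $S$ nodes $x$ have $c(x)=w$.
\item[(d)] $\E|N(x)|^8\le S^{20400\sigma}+1/S$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $|H|\le S$, take a spanning tree and let every $N(x)$ consist of its root. Otherwise divide the weight of each edge $xy$ by $\min\{R(x,S),R(y,S)\}$, and let $d'$ be the resulting metric. Suppose that a path starting at $x$ has length $\lambda$ and rescaled length $\lambda'$. By the Lipschitz property, $\lambda'<1/2$ implies $\lambda<R(x,S)$, and $\lambda\le R(x,S)/2$ implies $\lambda'\le2\lambda/R(x,S)$.

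Draw independent exponential variables $X_w$ of rate $\mu=80\ln S$. The value of $w$ at $x$ is $\min\{X_w,1/8\}-d'(x,w)$. Let $c(x)$ have the largest value at $x$. This value is nonnegative and is $1$-Lipschitz in $x$ with respect to $d'$. Let $N(x)$ consist of the nodes whose value is within $\sigma$ of it. If $w\in N(x)$, then also $w\in N(x')$ for the next node $x'$ on the fixed $d'$-shortest path to $w$. So one pointer per pair $(x,w)$ stores the paths.

In (a) we have $d'(x,y)\le\sigma/2$, which gives $c(y)\in N(x)$. Items (b) and (c) follow from $d'(y,c(y))\le1/8$ and from $d'(x,w)\le3/16$ for $w\in N(x)$.

For (d), only the at most $S$ nodes $w$ with $d'(x,w)\le3/16$ matter. With probability at least $1-S^{-9}$ none of their variables is truncated. Then $|N(x)|$ equals the number $Z$ of their untruncated values that are within $\sigma$ of the largest one. As in \cite{MPVX15}, condition on which $j$ values are the largest and on all the others. Memorylessness gives $\Pr[Z>j]\le(1-e^{-\mu\sigma})^j$. So $Z$ is dominated by a geometric variable $Y\ge1$ of mean $S^{80\sigma}$. Finally, $Y^8\le\prod_{j=1}^{Y-1}(1+255/j)=\binom{Y+254}{255}$, and the expectation of the right side is $(\E Y)^{255}$.\qed
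\end{proof}

\begin{lemma}[Contraction]\label{lem:contract}
If $|H|\ge2$, one can contract disjoint stars of $H$ to get a graph $H'$ with $|H'|\le|H|/2$, such that the following holds for all nodes $x\ne y$ with images $x',y'$. Every $x'$-$y'$ path of length $\lambda\ge0$ extends, using star edges, to an $x$-$y$ path of length at most $3\lambda+2d_H(x,y)$. Also, $R_H(x,S)\le3R_{H'}(x',S)+d_H(x,y)$ for every $S$.
\end{lemma}
\begin{proof}
The lightest edges at the nodes form a forest without isolated nodes. Two-color it, and contract the lightest edge of every node in the larger color class. This gives stars in which each leaf is attached by its own lightest edge. Extend each edge of a path in $H'$ at both ends to the centers of the stars. This at most triples its weight. Each of $x,y$ reaches the center of its star at cost at most $d_H(x,y)$. This proves the first claim. It also shows that a star at distance $\lambda$ from $x'$ has its center within $3\lambda+d_H(x,y)$ of $x$, which proves the second.\qed
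\end{proof}

\section{A Coarse Oracle with Constant Query Time}\label{sec:coarse}

\begin{theorem}\label{thm:coarse}
There are absolute constants $\ell_0,C_0$ and a structure of size $O(nt)$ that, given $u\ne v$ at distance $d$, finds a $u$-$v$ path of length $O(kd)$. The length is at most $(2k-1)d$ unless
\begin{equation}\label{eq:critical}
kd/C_0\le R_j(u)\le C_0kd\qquad\text{for some }1\le j\le\ell_0 .
\end{equation}
\end{theorem}

The following lemma, proved in Appendix~\ref{sec:prefix}, replaces a binary search over the levels.

\begin{lemma}\label{lem:prefix}
Suppose that each $v\in V$ has symbols $c_1(v),\dots,c_L(v)$ and nonempty sets of symbols $N_1(v),\dots,N_L(v)$. Let $c_0$ be constant on $V$, and suppose that for each $\ell\ge1$ the vertices with a given value of $c_{\ell-1}$ have at most $S_{\ell-1}$ values of $c_\ell$. Then there is a structure of size $O(\sum_{u}\prod_\ell|N_\ell(u)|^8)$ that, given $u,v$, computes in $O(1)$ time the largest $\ell\in[0,L]$ such that $c_i(v)\in N_i(u)$ for all $1\le i\le\ell$.
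\end{lemma}

\begin{proof}[of Theorem~\ref{thm:coarse}]
For $0\le\ell\le L$, let $G_\ell$ be obtained from $G$ by $\kappa_\ell=\lfloor\max\{\ell-\ell_0,0\}/25\rfloor$ successive rounds of Lemma~\ref{lem:contract}. A round does nothing to a one-node graph. Then $G_\ell=G$ for $\ell\le\ell_0$, $\sum_\ell|G_\ell|=O(n)$, and $3^{\kappa_\ell}\le\theta^{-\ell}$. We identify a vertex with its node in $G_\ell$, which is obtained by a level ancestor query in the tree of contractions.

The contracted edges form a forest $F$ in $G$. We {\em lift} a $u$-$v$ path of $G_\ell$ to $G$ by filling the gaps between its edges, and at its two ends, with paths of $F$. Iterating Lemma~\ref{lem:contract} shows that a path of length $\lambda$ lifts to one of length at most $3^{\kappa_\ell}(\lambda+d)$. With every stored path of $G_\ell$ we record its first and last vertices in $G$ and the length of its lift between them. Distances in $F$ are given by lowest common ancestors. So the lift of a concatenation of $O(1)$ stored paths can be found.

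For each $\ell$ we build the $\ell$-table of $G_\ell$, provided that $|G_\ell|>S_{\ell+1}$. For each $\ell\ge1$ we independently apply Lemma~\ref{lem:cover} to $G_\ell$, with $S=S_\ell$ and
\[
\sigma_\ell=\frac{1-\theta^2}{20400\,k\theta^{2\ell}}\le\frac1{16},
\]
and obtain $c_\ell$ and $N_\ell$. By item (c), Lemma~\ref{lem:prefix} applies to them. By item (d) and independence,
\[
\E\prod_\ell|N_\ell(u)|^8\le\prod_\ell\Big(t^{(1-\theta^2)\theta^{2\ell}}+\frac1{S_\ell}\Big)\le t\prod_\ell\Big(1+\frac1{S_\ell}\Big)=O(t).
\]
The expected total size is thus $O(nt)$, and we fix an outcome of this size.

Given $u,v$, compute $\ell$ by Lemma~\ref{lem:prefix}. If $u$ and $v$ coincide in $G_\ell$, lift the empty path, at cost at most $3^{\kappa_\ell}d\le\theta^{-L}d\le kd$. Otherwise lift the shorter of the path found by the $\ell$-table and, if $\ell\ge1$, the path through $c_\ell(v)$.

To bound its length, let $r=R_{G_\ell}(u,S_{\ell+1})$. If $\ell=L$ then $r=0$. If $\ell<L$ then $c_{\ell+1}(v)\notin N_{\ell+1}(u)$, so $R_{G_{\ell+1}}(u,S_{\ell+1})<4d/\sigma_{\ell+1}$ by item (a). Lemma~\ref{lem:contract} then gives $r\le13d/\sigma_{\ell+1}$. In either case $r$ is finite, so the $\ell$-table exists, and $r=O(k\theta^{2\ell}d)$.

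If $R_{G_\ell}(u,S_\ell)\ge100(r+d)$, the table finds a path of length at most $8r+5d$. If not, then $\ell\ge1$, and the path through $c_\ell(v)$ has length less than $100(r+d)$ by item (b). So the lifted path has length at most $101\cdot3^{\kappa_\ell}(r+d)\le C\theta^\ell kd$, where the constant $C$ does not depend on $\ell_0$.

Choose $\ell_0\ge1$ with $C\theta^{\ell_0}\le1$. We have $L>\ell_0$ since $k_0$ is large. If the returned path is longer than $(2k-1)d$, then $\ell<\ell_0$ and $G_\ell=G$. In this case $r=R_{\ell+1}(u)=O(kd)$ and $100(r+d)>(2k-1)d$. This gives \eqref{eq:critical} for a suitable $C_0\ge100$.\qed
\end{proof}

\section{Optimal Path-Reporting Distance Oracles}\label{sec:main}

\begin{theorem}\label{thm:main}
For every integer $k\ge1$, every weighted undirected graph $G$ on $n$ vertices has a path-reporting distance oracle of size $O(n^{1+1/k})$ with the following guarantee. Given $u,v$, it computes in $O(1)$ worst-case time the length of a $u$-$v$ path of length at most $(2k-1)\,d_G(u,v)$, and it lists this path in time linear in its number of edges.
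\end{theorem}

\paragraph{Proof Overview:} Call a pair {\em critical} if \eqref{eq:critical} holds for one of its endpoints. Theorem~\ref{thm:coarse} serves all other pairs. We split the critical pairs into easy ones (Section~\ref{sec:easy}) and hard ones (Section~\ref{sec:hard}). The construction depends on which of two regimes we are in. When $k$ is small, no additive loss in stretch can be tolerated, but there is room to store lower-order data in full. When $k$ is large, this room is missing, but lowering $k$ by $O(k/\ln t)$ costs only a constant factor in size.

\subsection{Parameters and Stored Paths}
We use an integer $J$, and put $\eta=1/J$. The {\em slopes} are the elements of
\[
\Gamma=\{2^i(1+j/J) : i\in\mathbb Z,\ 0\le j<J\}.
\]
The set $\Gamma$ is closed under halving, and consecutive slopes differ by a factor of at most $1+\eta$. For $u\ne v$, let $\delta(u,v)$ be the least slope that is greater than $d(u,v)$.

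\medskip\noindent{\bf Regime A: $k\le\ln t$.} Let $K=k$, $a=k-1$ and $\err(\delta)=0$. Take $J\ge2k$ so large that, for all $u,v$, every $u$-$v$ path of length at most $(1+\eta)(2k-1)d(u,v)$ has length at most $(2k-1)d(u,v)$. This is possible because only finitely many paths are shorter than any given bound. No size bound will depend on $J$ in this regime.

\medskip\noindent{\bf Regime B: $k>\ln t$.} Let $K=\ln^2t$, $J=\lceil\ln t\rceil$, $a=\lfloor(k-1)(1-2\eta)\rfloor$ and $\err(\delta)=\eta k\delta/8$.

\medskip
In both regimes, with $d=d(u,v)$,
\begin{equation}\label{eq:goal}
\text{a $u$-$v$ path of length at most } 2a\,\delta(u,v)+d+2\,\err(4d) \text{ has stretch at most } 2k-1 .
\end{equation}
In regime A this follows from the choice of $J$. In regime B the bound is at most $2(k-1)(1-\eta)d+d+\eta kd\le(2k-1)d$. Now define
\[
b=\frac tK,\quad h=\Big\lceil\frac{\ln n}{\ln b}\Big\rceil-1,\quad g=h-a,\quad m=a-10g,\quad T=\Big(\frac{n}{b^{10g+1}}\Big)^{1/m}.
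\]

\begin{lemma}\label{lem:par}
We have $\max\{1,\eta k\}\le g\le k/100$, $h+1\le2k$, $m\ge k/2$ and $1\le T=O(t)$.
\end{lemma}
\begin{proof}
Since $\sqrt t\le b<t$, we have $k\le h\le k+2k\ln K/\ln t$. Thus $g\ge k-a\ge\max\{1,\eta k\}$. In both regimes $k-1-a\le3k/\ln t$. So $g\le1+2\ln k$ in regime A, and $g=O(k\ln\ln t/\ln t)$ in regime B. In either case $g\ln K\le k/100$ for large $k_0,t_0$. This gives the bounds on $g$, on $h=a+g$ and on $m=h-11g$. Finally, $b^{10g+1}\le b^h<n$ and $T^m=t^m\cdot t^{k-1-a}K^{10g+1}\le t^me^{4k}\le(e^8t)^m$.\qed
\end{proof}

Let $C_1=8C_0$. A slope $\delta$ is {\em relevant} to $x$ if $R_j(x)\in[k\delta/C_1,\,C_1k\delta]$ for some $1\le j\le\ell_0$. Since $R_j$ is $1$-Lipschitz and $k\ge2C_0$, for every critical pair $u,v$ at distance $d$,
\begin{equation}\label{eq:relevant}
\text{every slope in $[d/2,4d]$ is relevant to every vertex of $\pi(u,v)$.}
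\end{equation}
A vertex $x$ will keep information for a larger set of slopes $W(x)$. In regime A let $W(x)=\Gamma$. In regime B let $W(x)$ consist of the slopes $\delta$ with $R_j(x)\in[\eta k\delta/64,\,2C_1k\delta]$ for some $1\le j\le\ell_0$. In that regime $|W(x)|=O(J\log J)=O(K)$. For large $t_0$, the set $W(x)$ contains all slopes relevant to $x$.

A path may run through vertices that keep nothing for its slope. The next lemma jumps over them.

\begin{lemma}\label{lem:jump}
For any ${\cal E}\subseteq V\times V$, one can store paths for some of the pairs of ${\cal E}$ in space $O(|{\cal E}|+n)$, so that the following holds. Suppose that $\delta$ is relevant to $x$, that $d(x,w)\le2k\delta$, and that $(z,w)\in{\cal E}$ for every $z\in\pi(x,w)$ with $\delta\in W(z)$. Then a path from $x$ to $w$ is stored, and its length is at most $d(x,w)+\err(\delta)$.
\end{lemma}
\begin{proof}
Add all pairs $(w,w)$ to ${\cal E}$. For $(x,w)\in{\cal E}$, call $z\in\pi(x,w)$ {\em missing} if $(z,w)\notin{\cal E}$. If the successor $x'$ of $x$ is not missing, store the edge $xx'$ and a pointer to $(x',w)$. Otherwise let $z'$ be the last missing vertex and $z''$ its successor. Store the edge $xx'$, the shortest $x'$-$z'$ path found by the $j$-tables of $G$ with $j<\ell_0$, the edge $z'z''$, and a pointer to $(z'',w)$. If all these tables fail, then no path is stored for $(x,w)$, nor for the pairs whose pointers lead to it. Each pair also records the length of its path, and takes $O(1)$ words in all.

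Now assume the hypothesis. If no vertex is missing, as always happens in regime A, the stored path is $\pi(x,w)$. Otherwise let $z,z'$ be the first and last missing vertices. We have $\delta\notin W(z)$, $R_0(z)=\infty$ and $R_{\ell_0}(z)\le R_{\ell_0}(x)+2k\delta\le2C_1k\delta$. Hence there is $j<\ell_0$ with
\[
R_{j+1}(z)<\eta k\delta/64\qquad\text{and}\qquad R_j(z)>2C_1k\delta .
\]
The same holds for $z'$, and with the same $j$, because the radii are $1$-Lipschitz and $d(z,z')\le2k\delta$. By Lemma~\ref{lem:table}, the $j$-table finds a $z$-$z'$ path of length at most $d(z,z')+\eta k\delta/8$.\qed
\end{proof}

\subsection{Easy Pairs}\label{sec:easy}
Give the vertices independent {\em levels} $r_w\in\{0,\dots,h\}$, with $\Pr[r_w\ge i]=b^{h+1-i}/n$ for $1\le i\le h$. Then $\Pr[r_w\ge i]\le b\Pr[r_w\ge i+1]$ for $0\le i<h$. Let $A_i=\{w:r_w\ge i\}$. For a vertex $x$ and a slope $\delta$, define
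\[
\varphi_x(\delta)=\max_w\,\{r_w\delta-d(x,w)\},\qquad B_x(\delta)=\{w: r_w\delta-d(x,w)>\varphi_x(\delta)-\delta\}.
\]
The maximizer $w_x(\delta)$ is the {\em leader}, and we put $\rho_x(\delta)=d(x,w_x(\delta))$. Note that $\varphi_x(\delta)$ is nonnegative and $1$-Lipschitz in $x$. If $\delta<\delta'$ have leaders $w,w'$, then
\begin{equation}\label{eq:mono}
(r_{w'}-r_w)\,\delta\ \le\ \rho_x(\delta')-\rho_x(\delta)\ \le\ (r_{w'}-r_w)\,\delta'.
\end{equation}
So the level of the leader and $\rho_x$ are both nondecreasing in the slope. Only one vertex of each level can ever be the leader of $x$.

Apply Lemma~\ref{lem:jump} to ${\cal E}_1=\{(x,w): w\in B_x(\delta)\text{ for some }\delta\in W(x)\}$, and denote the stored paths by $P(x,w)$.

\begin{lemma}\label{lem:size1}
$\E|{\cal E}_1|=O(nt)$.
\end{lemma}
\begin{proof}
If $w\in B_x(\delta)$ has level $i<h$, then $w$ is closer to $x$ than every vertex of $A_{i+1}$. As in \cite{TZ05}, the expected number of such vertices in $A_i$ is at most $b$. Also $\E|A_h|=b$. So $\E|\bigcup_\delta B_x(\delta)|\le(h+1)b$, which is $O(t)$ in regime A.

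For regime B, fix $x,\delta,w$ and the levels of all vertices except $w$. Then $w\in B_x(\delta)$ exactly when $r_w\ge i$, for some threshold $i\ge0$, and $w$ is the leader when $r_w\ge i+1$. By considering $i<h$ and $i\ge h$ separately, we get $\Pr[w\in B_x(\delta)]\le b\Pr[w=w_x(\delta)]+b/n$. Hence $\E|B_x(\delta)|\le2b$. Now use $|W(x)|=O(K)$.\qed
\end{proof}

\begin{lemma}\label{lem:close}
Suppose that $\delta$ is relevant to $x$ and $y$, and that $d(x,y)<\delta$. Then for some $w\in\{w_x(\delta),w_y(\delta)\}$ the paths $P(x,w)$ and $P(y,w)$ are stored, and their total length is at most $2\max\{\rho_x(\delta),\rho_y(\delta)\}+d(x,y)+2\,\err(\delta)$.
\end{lemma}
\begin{proof}
Say $\varphi_x(\delta)\ge\varphi_y(\delta)$, and let $w=w_x(\delta)$. Then $r_w\delta-d(y,w)>\varphi_x(\delta)-\delta\ge\varphi_y(\delta)-\delta$, so $w$ lies in both $B_x(\delta)$ and $B_y(\delta)$. Both distances to $w$ are less than $(h+1)\delta\le2k\delta$. As $z$ moves along a shortest path towards $w$, the quantity $r_w\delta-d(z,w)$ grows at least as fast as $\varphi_z(\delta)$, so $w$ stays in $B_z(\delta)$. Thus Lemma~\ref{lem:jump} applies to both pairs.\qed
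\end{proof}

\begin{definition}
A slope $\delta$ is {\em easy} for $x$ if $\varphi_x(\delta)\ge g\delta$ or $\rho_x(\delta)\le(a-2g)\delta$. A critical pair $u,v$ is {\em easy} if $\delta(u,v)$ is easy for both $u$ and $v$, and {\em hard} otherwise.
\end{definition}
An easy slope satisfies $\rho_x(\delta)\le a\delta$, because $\rho_x(\delta)+\varphi_x(\delta)\le h\delta$. So it would serve an easy pair. The query does not know $\delta(u,v)$, but a constant number of slopes can stand in for all the easy ones.

\begin{lemma}\label{lem:pierce}
Every vertex $x$ has a set $\Sigma(x)$ of $O(1)$ slopes with the following property. For every $\delta$ that is relevant to $x$ and easy for $x$, there is $\delta'\in\Sigma(x)$ with $\delta\le\delta'<2\delta$ and $\rho_x(\delta')\le a\delta$.
\end{lemma}
\begin{proof}
The relevant slopes lie in $O(1)$ ranges of the form $[2^i,2^{i+1})$. Fix one of them. For an easy $\delta$ in it, the slopes $\delta'\in[\delta,2^{i+1})$ with $\rho_x(\delta')\le a\delta$ form an interval of $\Gamma$ that starts at $\delta$. We show that no five of these intervals are pairwise disjoint. It follows that four slopes meet all of them, and we put these in $\Sigma(x)$.

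Suppose that $\delta_1<\dots<\delta_5$ start disjoint intervals, so $\rho_x(\delta_{j+1})>a\delta_j$. Put $y_j=\rho_x(\delta_j)/\delta_j\le a$ and $\psi_j=\varphi_x(\delta_j)/\delta_j$. The leader at $\delta_j$ has level $\lambda_j=y_j+\psi_j$. We have $y_{j+1}>a/2$ and $1-\delta_j/\delta_{j+1}>(a-y_{j+1})/a$. Evaluating the leader of $\delta_j$ at the slope $\delta_{j+1}$ gives, for $j\ge2$,
\[
\psi_{j+1}\ \ge\ \psi_j+y_j\,(1-\delta_j/\delta_{j+1})\ \ge\ \psi_j+(a-y_{j+1})/2 .
\]
Since $\delta_3$ is easy, either $\psi_3\ge g$ or $a-y_3\ge2g$. The case $j=2$ shows that $\psi_3\ge g$ either way. The case $j=3$ now gives $\psi_4-g\ge(a-y_4)/2$. As $a-y_4=(h-\lambda_4)+(\psi_4-g)$, we obtain $(a-y_4)/2\ge h-\lambda_4$. Finally, by \eqref{eq:mono},
\[
(\lambda_5-\lambda_4)\,\delta_5\ \ge\ \rho_x(\delta_5)-\rho_x(\delta_4)\ >\ (a-y_4)\,\delta_4\ \ge\ (h-\lambda_4)\,\delta_5 .
\]
So $\lambda_5>h$, a contradiction.\qed
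\end{proof}

\begin{lemma}\label{lem:easy}
For an easy pair $u,v$ there are $\delta'\in\Sigma(u)\cup\Sigma(v)$, relevant to both $u$ and $v$, and $w\in\{w_u(\delta'),w_v(\delta')\}$, such that $P(u,w)$ and $P(v,w)$ form a path of stretch at most $2k-1$.
\end{lemma}
\begin{proof}
Let $d=d(u,v)$ and $\delta=\delta(u,v)$. By \eqref{eq:relevant} we may apply Lemma~\ref{lem:pierce} to $u$ and to $v$. Let $\delta'$ be the smaller of the two resulting slopes. Then $d<\delta'\le4d$, so $\delta'$ is relevant to both vertices. By monotonicity, $\rho_u(\delta')$ and $\rho_v(\delta')$ are at most $a\delta$. Apply Lemma~\ref{lem:close} and \eqref{eq:goal}.\qed
\end{proof}

\subsection{Hard Pairs}\label{sec:hard}
For every hard pair $u,v$, fix an endpoint for which $\delta(u,v)$ is not easy, and call it the {\em anchor} of the pair. Let $\omega=1+g/m$, and define
\[
\tau(y)=\min_{m+g\,\le\, i\,\le\, h}\ \frac{d(y,A_i)}{i-g}.
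\]
The function $\tau$ is $(1/m)$-Lipschitz, and it is finite if there is a hard pair. For an anchor $x$, let $s(x)$ be the largest slope that does not exceed $\tau(x)$. The next lemma shows that the anchor essentially knows the distance of its pair, and that the pair has a short path with a short description.

\begin{lemma}\label{lem:bridge}
Let $u,v$ be a hard pair with anchor $x$, and let $\delta=\delta(u,v)$.
\begin{enumerate}
\item[(a)] $\delta\le s(x)\le\omega\delta$.
\item[(b)] There is a $u$-$v$ path of length at most $10g\delta$, called the {\em bridge}, that consists of one edge and four of the paths $P(\cdot,\cdot)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Since $\varphi_x(\delta)<g\delta$, we have $d(x,A_i)>(i-g)\delta$ for all $i$. Hence $\tau(x)>\delta$. The leader has some level $\lambda$ with $\lambda\delta\ge\rho_x(\delta)>(a-2g)\delta$, so $\lambda\ge m+g$. Therefore $\tau(x)\le\lambda\delta/(\lambda-g)\le\omega\delta$.

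(b) Let $z\in\pi(u,v)$, and let $w=w_z(\delta/2)$. Then $r_w\delta/2\ge\rho_z(\delta/2)$, and so
\[
\rho_z(\delta/2)\ \le\ r_w\delta-d(z,w)\ \le\ \varphi_z(\delta)\ <\ (g+1)\delta .
\]
Split $\pi(u,v)$ into one edge and two subpaths of length at most $d(u,v)/2<\delta/2$. By \eqref{eq:relevant}, we may replace each subpath using Lemma~\ref{lem:close} with slope $\delta/2$. The total length is at most $4(g+1)\delta+d(u,v)+4\,\err(\delta/2)$. This is at most $10g\delta$, since $g\ge\max\{1,\eta k\}$.\qed
\end{proof}

\paragraph{Construction:} The {\em window} $U_i$, for $i\in\mathbb Z$, is the set of anchors $x$ with $s(x)\in[\omega^i,\omega^{i+1})$. Both endpoints of a hard pair {\em participate} in the window of its anchor. If $y$ is an endpoint of a hard pair with anchor $x$, then $|\tau(y)-\tau(x)|\le\tau(x)/m$. Since $\eta$ and $1/m$ are at most $g/m$, it follows that $s(x)/\tau(y)\in[\omega^{-2},\omega^2]$. So every vertex participates in at most five windows.

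Each anchor $w$ independently draws $q_w\in\{0,\dots,m-1\}$, with $\Pr[q_w\ge j]=T^{-j}$. Its {\em value} at a vertex $y$ is
\[
f_w(y)=q_w\,s(w)-d(y,w),
\]
and its {\em priority} at $y$ is the pair $(s(w),f_w(y))$. Priorities are compared lexicographically. We say that $w$ {\em captures} $y$ if $f_w(y)\ge0$. The {\em home} of $y$ in the window $U_i$ is the anchor of highest priority at $y$ among those of $U_i$ that capture $y$, if there are any.

Consider a hard pair with anchor $x\in U_i$, and let $\delta$ be its slope. The anchor captures itself, so it has a home. Name the endpoints $u,v$ so that the priority of the home of $u$ at $u$ is at least that of the home of $v$ at $v$. An endpoint without a home counts as lowest. Let $w$ be the home of $u$. We say that the pair {\em creates the key} $(v,w)$. By Lemma~\ref{lem:bridge}(a),
\begin{equation}\label{eq:home}
d(u,v)<\delta\le s(x)\le s(w)\le\omega^2\delta
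\quad\text{and}\quad
d(u,w)\le(m-1)\,s(w)\le(m+3g)\,\delta .
\end{equation}

We next store {\em home paths} $Q(u,w)$, from participants to their homes. In regime A we use the following lemma, proved in Appendix~\ref{sec:lists}.

\begin{lemma}\label{lem:lists}
Suppose that $k\le\ln t$. After $O(nt)$ words have been stored once, for any $u,w$ a $u$-$w$ path of length at most $(1+1/k)\,d(u,w)$ can be stored in $O(t)$ more words.
\end{lemma}

In regime B we apply Lemma~\ref{lem:jump} to the following set ${\cal E}_2$. For each vertex $z$ and each slope $s\in W(z)$, it contains $(z,w)$, where $w$ has the largest value at $z$ among the anchors with $s(w)=s$, if there are any. Thus $|{\cal E}_2|=O(nK)$. If $w$ is a home of $u$, then $w$ is this maximizer for $u$ and $s=s(w)$, and hence also for every vertex of $\pi(u,w)$. In the situation of \eqref{eq:home} we have $s(w)\le2\delta\le4d(u,v)$, so $s(w)$ is relevant to $u$ by \eqref{eq:relevant}. Lemma~\ref{lem:jump} then applies with slope $s(w)$.

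In both regimes the home paths take $O(nt)$ space. In the situation of \eqref{eq:home}, the path $Q(u,w)$ is longer than $d(u,w)$ by at most $g\delta$, so its length is at most $(m+4g)\delta$.

Finally, we keep a dictionary of the keys. A hard pair $u,v$ that creates $(v,w)$ offers a path from $v$ to $w$, namely its bridge followed by $Q(u,w)$. With each key we store the shortest path offered for it. This takes $O(1)$ words per key.

\begin{lemma}\label{lem:hard}
If the hard pair $u,v$ creates the key $(v,w)$, then $Q(u,w)$ and the path stored with the key form a $u$-$v$ path of stretch at most $2k-1$.
\end{lemma}
\begin{proof}
The total length is at most $2(m+4g)\delta+10g\delta\le2a\delta$, where $\delta=\delta(u,v)$. Apply \eqref{eq:goal}.\qed
\end{proof}

\paragraph{Bounding the Number of Keys:} It remains to show that the dictionary is small. This is where we use the priority given to larger slopes.

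\begin{lemma}\label{lem:keys}
The expected number of keys is $O(nt)$.
\end{lemma}
\begin{proof}
Condition on the levels $r$. They determine the hard pairs, the windows and the participants. Fix $w\in U_i$, a participant $v$ of $U_i$, and all variables $q_{w'}$ with $w'\ne w$. Let $j$ be the least nonnegative integer with the following property: if $q_w$ were $j$, then $w$ would capture $v$, with strictly higher priority than every other anchor of $U_i$ that captures $v$. Here we allow $j\ge m$, and we put $j=\infty$ if there is no such integer.

Suppose that some pair $u,v$ creates the key $(v,w)$. By \eqref{eq:home},
\[
f_w(v)+s(w)\ >\ f_w(v)+d(u,v)\ \ge\ f_w(u)\ \ge\ 0 .
\]
By the naming of $u$ and $v$, every anchor of $U_i$ that captures $v$ has priority at most $(s(w),f_w(u))$ at $v$. Hence $q_w+1\ge j$, and in particular $j\le m$. The displayed inequality also shows that
\[
d(v,w)\ <\ m\,s(w)\ \le\ m\,\tau(w)\ \le\ d(w,A_{m+g}).
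\]

If $j\le m-1$, then $\Pr[q_w\ge j-1]\le T\Pr[q_w\ge j]$, and $q_w\ge j$ makes $w$ the home of $v$. If $j=m$, then $\Pr[q_w\ge j-1]=T^{1-m}$. Therefore
\[
\Pr[(v,w)\text{ is a key}]\ \le\ T\cdot\Pr[w\text{ is the home of $v$ in }U_i]+T^{1-m}\cdot{\bf 1}\big[d(v,w)<d(w,A_{m+g})\big].
\]
The first terms sum to at most $5nT$. For the second terms we take the expectation over the levels. A vertex lies in $A_{m+g}$ with probability $b^{10g+1}/n=T^{-m}$. So for each $w\in V$, the expected number of vertices closer to $w$ than $A_{m+g}$ is at most $T^m$. The second terms thus contribute at most $nT$ in expectation, and $T=O(t)$.\qed
\end{proof}

\subsection{Answering Path Queries}
Besides the structure of Theorem~\ref{thm:coarse}, the paths $P$ and $Q$, and the keys, each vertex $x$ stores its at most five homes, the set $\Sigma(x)$, and its leaders.

To store the leaders, represent each of the $O(n)$ slopes of $\Sigma^*=\bigcup_x\Sigma(x)$ by its rank. On $W(x)\cap\Sigma^*$, the leader of $x$ is a step function with at most $\min\{h+1,|W(x)|\}=O(K)$ steps. Since $K=O(\log^2n)$, a predecessor structure of size $O(K)$ evaluates it in constant time. For a slope outside $W(x)$ the answer may be arbitrary.

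By Theorem~\ref{thm:coarse} and Lemmas~\ref{lem:size1} and~\ref{lem:keys}, the expected total size is $O(nt)$. The stretch bounds hold for every outcome of the random choices, so we fix an outcome of size $O(nt)=O(n^{1+1/k})$.

Given $u\ne v$, we collect the following candidates, skipping any whose parts are not stored.
\begin{enumerate}
\item The path of Theorem~\ref{thm:coarse}.
\item For each $\delta\in\Sigma(u)\cup\Sigma(v)$ and each $w\in\{w_u(\delta),w_v(\delta)\}$, the path formed by $P(u,w)$ and $P(v,w)$.
\item For each home $w$ of $u$, the path formed by $Q(u,w)$ and the path of the key $(v,w)$. We do the same with $u$ and $v$ exchanged.
\end{enumerate}
There are $O(1)$ candidates, each is a $u$-$v$ path in $G$, and their lengths are obtained in $O(1)$ time. We return the shortest. It is listed in linear time, because apart from $O(1)$ initial steps, every $O(1)$ pointers that we follow produce an edge.

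If the pair is not critical, the first candidate has stretch at most $2k-1$. If it is easy, one of the second kind does, by Lemma~\ref{lem:easy}. If it is hard, one of the third kind does, by Lemma~\ref{lem:hard}. This completes the proof of Theorem~\ref{thm:main}.

\section{Conclusions}
Up to constant factors in size and query time, path-reporting oracles achieve the same tradeoff as the best oracles that only estimate distances, for every $k$. Two questions remain. Our construction inspects all pairs of vertices, and it would be interesting to build such an oracle in time close to the $O(k|E|n^{1/k})$ of Thorup and Zwick. Also, the tables of Lemma~\ref{lem:table} are shared by many vertices, so we obtain no labeling scheme. We do not know whether distance labels of $O(1)$ words can achieve stretch $O(\log n)$.

\begin{thebibliography}{MPVX15}

\bibitem[ACE$^+$20]{ACEFN20} I.~Abraham, S.~Chechik, M.~Elkin, A.~Filtser, O.~Neiman. Ramsey spanning trees and their applications. {\em ACM Trans. Algorithms} 16, 2020.

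\bibitem[BF04]{BF04} M.~Bender, M.~Farach-Colton. The level ancestor problem simplified. {\em Theor. Comput. Sci.} 321, 2004.

\bibitem[CE06]{CE06} D.~Coppersmith, M.~Elkin. Sparse sourcewise and pairwise distance preservers. {\em SIAM J. Discrete Math.} 20, 2006.

\bibitem[Che14]{C14} S.~Chechik. Approximate distance oracles with constant query time. STOC 2014.

\bibitem[Che15]{C15} S.~Chechik. Approximate distance oracles with improved bounds. STOC 2015.

\bibitem[CL26]{CL26} S.~Chechik, G.~Lifshitz. Tree covers for directed graphs: distance oracles, routing schemes and spanners. arXiv:2611.04731, 2026.

\bibitem[CZ24]{CZ24} S.~Chechik, T.~Zhang. Path-reporting distance oracles with logarithmic stretch and linear size. ICALP 2024.

\bibitem[EN19]{EN19} M.~Elkin, O.~Neiman. Efficient algorithms for constructing very sparse spanners and emulators. {\em ACM Trans. Algorithms} 15, 2019.

\bibitem[ENW16]{ENW16} M.~Elkin, O.~Neiman, C.~Wulff-Nilsen. Space-efficient path-reporting approximate distance oracles. {\em Theor. Comput. Sci.} 651, 2016. arXiv:1410.0768.

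\bibitem[EP04]{EP04} M.~Elkin, D.~Peleg. $(1+\epsilon,\beta)$-spanner constructions for general graphs. {\em SIAM J. Comput.} 33, 2004.

\bibitem[EP16]{EP16} M.~Elkin, S.~Pettie. A linear-size logarithmic stretch path-reporting distance oracle for general graphs. {\em ACM Trans. Algorithms} 12, 2016.

\bibitem[ES23]{ES23} M.~Elkin, I.~Shabat. Path-reporting distance oracles with logarithmic stretch and size $O(n\log\log n)$. FOCS 2023. Full version: arXiv:2304.04445.

\bibitem[ES26]{ES26} M.~Elkin, I.~Shabat. Near-optimal almost-Ramsey spanning tree covers, via layered clusterings. arXiv:2612.01837, 2026.

\bibitem[FGV21]{FGV21} S.~Forster, M.~Gr\"osbacher, T.~de Vos. An improved random shift algorithm for spanners and low diameter decompositions. OPODIS 2021.

\bibitem[FKS84]{FKS84} M.~Fredman, J.~Koml\'os, E.~Szemer\'edi. Storing a sparse table with $O(1)$ worst case access time. {\em J. ACM} 31, 1984.

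\bibitem[FW93]{FW93} M.~Fredman, D.~Willard. Surpassing the information theoretic bound with fusion trees. {\em J. Comput. Syst. Sci.} 47, 1993.

\bibitem[HMP01]{HMP01} T.~Hagerup, P.~B.~Miltersen, R.~Pagh. Deterministic dictionaries. {\em J. Algorithms} 41, 2001.

\bibitem[HT84]{HT84} D.~Harel, R.~Tarjan. Fast algorithms for finding nearest common ancestors. {\em SIAM J. Comput.} 13, 1984.

\bibitem[LS93]{LS93} N.~Linial, M.~Saks. Low diameter graph decompositions. {\em Combinatorica} 13, 1993.

\bibitem[MN07]{MN07} M.~Mendel, A.~Naor. Ramsey partitions and proximity data structures. {\em J. Eur. Math. Soc.} 9, 2007.

\bibitem[MPVX15]{MPVX15} G.~Miller, R.~Peng, A.~Vladu, S.~C.~Xu. Improved parallel algorithms for spanners and hopsets. SPAA 2015.

\bibitem[MPX13]{MPX13} G.~Miller, R.~Peng, S.~C.~Xu. Parallel graph decompositions using random shifts. SPAA 2013.

\bibitem[NS24]{NS24} O.~Neiman, I.~Shabat. Path-reporting distance oracles with linear size. SWAT 2024.

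\bibitem[TZ05]{TZ05} M.~Thorup, U.~Zwick. Approximate distance oracles. {\em J. ACM} 52, 2005.

\bibitem[Wul13]{W13} C.~Wulff-Nilsen. Approximate distance oracles with improved query time. SODA 2013.

\end{thebibliography}

\appendix

\section{Finding the Level in Constant Time}\label{sec:prefix}
We prove Lemma~\ref{lem:prefix}. For each $\ell$, fix a binary code with at least $S_{\ell-1}$ codewords, length $O(\log S_{\ell-1})$ and relative distance at least $1/4$. Such a code exists by the Gilbert--Varshamov bound. Give a codeword to every pair $(w,w')$ that occurs as $(c_{\ell-1}(v),c_\ell(v))$, so that pairs with the same $w$ get distinct codewords. Each vertex $v$ stores the concatenation $Y(v)$ of its $L$ codewords, which we call its {\em fields}. This string has $O(\sum_\ell\log S_{\ell-1})=O(\log n)$ bits.

Fix $u$, let $N_0(u)$ consist of the value of $c_0$, and put $\nu_\ell=|N_\ell(u)|$. In field $\ell$ we wish to separate the codewords of $(w,w')$ and $(w,w'')$, whenever both exist, for all $w\in N_{\ell-1}(u)$ and distinct $w',w''\in N_\ell(u)$. There are at most $\nu_{\ell-1}\nu_\ell^2/2$ such pairs of codewords. By averaging, some bit position separates a quarter of the pairs not yet separated. So $2.5\log_2(\nu_{\ell-1}\nu_\ell^2)$ positions separate them all. Let $M(u)$ be the mask of the positions chosen in all fields. It has at most $8\sum_\ell\log_2\nu_\ell$ ones.

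For each setting $y$ of the masked bits, define a sequence as follows. Let $w_0$ be the value of $c_0$. Let $w_\ell$ be the element of $N_\ell(u)$ for which $(w_{\ell-1},w_\ell)$ has a codeword that agrees with $y$ on the masked positions of field $\ell$. There is at most one such element, and we stop if there is none. A dictionary at $u$ maps $y$ to the number $\ell'$ of completed steps and to the concatenation $Y'$ of their codewords. Its size is $O(\prod_\ell\nu_\ell^8)$.

A query looks up the bits of $Y(v)$ under $M(u)$. It returns the number of leading fields, at most $\ell'$, on which $Y'$ agrees with $Y(v)$. This takes an exclusive-or, a most significant bit computation, and a lookup of the field that contains a given bit.

If $c_i(v)\in N_i(u)$ for all $i\le\ell$, then by induction $w_i=c_i(v)$ for all $i\le\ell$, so the first $\ell$ fields agree. Conversely, if the first $\ell\le\ell'$ fields agree, then by induction $c_i(v)=w_i\in N_i(u)$ for all $i\le\ell$. So the answer is correct.\qed

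\section{Near-Shortest Paths as Short Lists}\label{sec:lists}
We prove Lemma~\ref{lem:lists}. Store the $\ell$-tables of $G$ itself for all $0\le\ell\le L$. They take $O(nL+nt)=O(nt)$ words. Let $\epsilon=k^{-2}$ and $\Lambda_\ell=\epsilon^\ell d(u,w)$. A subpath of $\pi(u,w)$ is an {\em $\ell$-piece} if its length is at most $\Lambda_\ell$ and all its vertices satisfy $R_\ell(z)\ge200\Lambda_\ell$. The whole path is a $0$-piece.

We process an $\ell$-piece as follows. Call a vertex $z$ of it {\em dense} if $R_{\ell+1}(z)<200\Lambda_{\ell+1}$, and note that $200\Lambda_{\ell+1}\le\Lambda_\ell$. If there are dense vertices, Lemma~\ref{lem:table} lets us replace the part between the first and the last of them by a path from the $\ell$-table. This adds at most $1600\Lambda_{\ell+1}$ to the length.

The remaining vertices form at most two subpaths and are not dense. Cut these subpaths greedily into maximal subpaths of length at most $\Lambda_{\ell+1}$, separated by single edges. This gives at most $1/\epsilon+2$ subpaths. Each is an $(\ell+1)$-piece, and we process it recursively. For $\ell=L$ every vertex is dense, so the recursion ends there.

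There are at most $(1/\epsilon+2)^\ell$ pieces at depth $\ell$. The total added length is therefore at most
\[
1600\,\epsilon\,(L+1)(1+2\epsilon)^L\,d(u,w)\ \le\ d(u,w)/k ,
\]
because $L=O(\log k)$ and $k\ge k_0$. We store the resulting path as a list of edges and nonempty table paths, together with its length. The list has $k^{O(\log k)}=O(e^k)=O(t)$ items.\qed

\end{document}
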